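\documentclass[12pt]{article}
\usepackage[letterpaper,hmargin=1.1in,top=1in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The crossover from stability to disorder chaos\\
in the critical Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limiting law of the overlap between two critical SK models with Ising spins whose couplings have correlation $1-\delta$, for every sequence $\delta=\delta_N$ for which $N^{1/3}\delta$ has a limit in $[0,\infty]$. When this limit is finite, the quenched law converges to a non-Gaussian law, given by a double contour integral over the Airy$_1$ line ensemble and its eigenvector flow. When it is infinite, the quenched law is asymptotically Gaussian with variance $1/(N\delta)$. The limits do not depend on the distribution of the couplings.
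\end{abstract}

\section{Introduction}
The Sherrington--Kirkpatrick (SK) model at its critical temperature is the probability measure $\mu(\sigma)\propto e^{H(\sigma)}$ on $\{-1,1\}^N$, where
\[
H(\sigma)=\frac1{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j
\]
and the couplings $J_{ij}$ are independent, with mean zero and variance one. For Gaussian couplings we may write $H(\sigma)=\frac12\sigma\cdot W\sigma$, where $W$ is a GOE matrix with off-diagonal variance $1/N$. The diagonal of $W$ only adds a constant. The same quadratic form on the sphere of radius $\sqrt N$ defines the spherical model. Let $Z$ and $Z^{\sph}$ be the averages of $\exp(\frac12\sigma\cdot W\sigma)$ over the cube and over the sphere.

Du and Huang recently determined the critical behavior of the overlap $N^{-1}\sigma^1\cdot\sigma^2$ of two independent samples from one Gibbs measure.

\begin{theorem*}[Du and Huang \cite{DH1,DH2}]
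Let the couplings be Gaussian, and let $Q=N^{-2/3}\sigma^1\cdot\sigma^2$.
\begin{enumerate}
\item There is $c>0$ such that $\E\langle e^{c|Q|}\rangle\le2$ and $\E\langle e^{c|Q|}\rangle^{\sph}\le 2$ for large $N$.
\item $\E(Z/Z^{\sph}-1)^2=O(N^{-1/3})$.
\item The laws of $Q$ under $\langle\cdot\rangle$ and under $\langle\cdot\rangle^{\sph}$ converge in distribution to the same random probability measure.
\end{enumerate}
\end{theorem*}
We refer to these statements as (DH1)--(DH3).

\emph{Disorder chaos} is the loss of overlap caused by a small change of the couplings \cite{BM,Ch}. To measure it, take independent pairs $(J_{ij},\tilde J_{ij})$ with a common law, which may depend on $N$, such that
\begin{equation}\label{eq:couplings}
\begin{gathered}
(J,\tilde J)\overset{d}{=}(-J,-\tilde J),\qquad \E J^2=\E\tilde J^2=1,\\
\E J\tilde J=1-\delta,\qquad \E e^{c_0(|J|+|\tilde J|)}\le C_0 .
\end{gathered}
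\end{equation}
Here $\delta=\delta_N\in[0,1]$, and $c_0,C_0>0$ are fixed. Let $\sigma$ and $\tilde\sigma$ be independent samples from the two Gibbs measures $\mu$ and $\tilde\mu$, and write $\langle\cdot\rangle$ for the average over them. From now on,
\[
R=\frac{\sigma\cdot\tilde\sigma}{N},\qquad Q=N^{1/3}R,\qquad s_N=N^{1/3}\delta_N .
\]
On the basis of a replica computation, Aspelmeier \cite{As1,As2} predicted that the law of $R$ passes from its critical form to a Gaussian form when $\delta$ is of order $N^{-1/3}$. In this paper we prove this prediction and compute the crossover.

The answer involves the curves $a_1(r)<a_2(r)<\cdots$, $r\ge0$, which describe the top eigenvalues of the stationary GOE process (Section \ref{sec:rmt}). Fix $s\ge0$ and write $a_j=a_j(0)$, $\tilde a_j=a_j(s)$. For $\Re z>-a_1$, put
\begin{equation}\label{eq:S}
\begin{aligned}
S(z)&=\lim_{L\to\infty}\Big(\sum_{j\ge1}\Big(\frac1{z+a_j}-\frac1{\ii L+a_j}\Big)-\sqrt{\ii L}\Big),\\
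D(z)&=\exp\Big(-\frac12\int_{1-a_1}^zS(u)\,\dd u\Big),
\end{aligned}
\end{equation}
where the limit is in probability. Define $\tilde S$ and $\tilde D$ from $\tilde a$ in the same way. Let $B_{jl}=B_{lj}$, $j<l$, be independent standard Brownian motions, independent of the curves, and consider the eigenvector flow
\begin{equation}\label{eq:flow}
\dd\Omega_{kj}=\sqrt2\sum_{l\ne j}\frac{\Omega_{kl}\,\dd B_{jl}}{a_l(r)-a_j(r)}-\sum_{l\neq j}\frac{\Omega_{kj}\,\dd r}{(a_l(r)-a_j(r))^2},\qquad\Omega(0)=I.
\end{equation}
We define $\Omega(s)$ as the limit, as $K\to\infty$, of the solutions of \eqref{eq:flow} with all indices restricted to $\{1,\dots,K\}$. Finally, let
\[
T_{kj}(z,w)=\frac{\Omega_{kj}(s)}{\sqrt{z+a_k}\,\sqrt{w+\tilde a_j}} .
\]
We will show that these objects exist, and that there is a random probability measure $\cP_s$ such that, for all real $h$,
\begin{equation}\label{eq:limit}
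\int e^{hx}\,\cP_s(\dd x)=\frac{\displaystyle\iint D(z)\tilde D(w)\det\big(I-h^2TT^{\top}\big)^{-1/2}\,\dd z\,\dd w}{\displaystyle\int D(z)\,\dd z\int\tilde D(w)\,\dd w}.
\end{equation}
All contours are the line $\gamma+\ii\mathbb R$, for any $\gamma>2|h|+1-\min(a_1,\tilde a_1)$. The power of the determinant is defined by the series of $\operatorname{tr}\log(I-h^2TT^\top)$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:couplings}.
\begin{enumerate}
\item[(a)] If $s_N\to s\in[0,\infty)$, the law of $Q$ under $\langle\cdot\rangle$ converges in distribution to $\cP_s$, jointly with all its moments. Moreover $\E\langle Q^p\rangle\to\E\int x^p\,\dd\cP_s$ for each $p\in\mathbb N$. Almost surely, $\cP_s$ is not a nondegenerate Gaussian law.
\item[(b)] If $s_N\to\infty$, each moment $\langle(\sqrt{N\delta}\,R)^p\rangle$ converges in $L^2$ to the corresponding standard Gaussian moment. In particular, the law of $\sqrt{N\delta}\,R$ under $\langle\cdot\rangle$ converges in probability to $\mathcal N(0,1)$.
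\end{enumerate}
\end{theorem}

The two regimes are joined by a single scaling function,
\[
\varphi(s)=\E\int x^2\,\cP_s(\dd x).
\]

\begin{theorem}\label{thm:scaling}
The function $\varphi$ is continuous, completely monotone and strictly decreasing on $[0,\infty)$, and $s\varphi(s)=1+O(s^{-1}\log s)$ as $s\to\infty$. Under \eqref{eq:couplings}, uniformly in $\delta\in[0,1]$,
\begin{equation}\label{eq:scaling}
\E\langle R^2\rangle=(1+o(1))\,N^{-2/3}\varphi(N^{1/3}\delta).
\end{equation}
For jointly Gaussian couplings, the free energies $F=\log\sum_\sigma e^{H(\sigma)}$ and $\tilde F=\log\sum_\sigma e^{\tilde H(\sigma)}$ (without diagonal terms) satisfy, uniformly in $\delta\in[0,1]$,
\begin{equation}\label{eq:cov}
\operatorname{Cov}(F,\tilde F)=\frac12\int_{N^{1/3}\delta}^{N^{1/3}}\varphi(s)\,\dd s-\frac{1-\delta}2+o(1).
\end{equation}
\end{theorem}

\paragraph{Remarks}
\begin{enumerate}
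\item Since $\langle R^2\rangle=N^{-2}\sum_{i,j}\mu(\sigma_i\sigma_j)\tilde\mu(\sigma_i\sigma_j)$, the ratio $\varphi(s)/\varphi(0)$ is the limiting correlation between the two spin correlation matrices. It tends to $1$ as $s\to0$ and to $0$ as $s\to\infty$. The measure $\cP_0$ is the limit in (DH3).
\item Condition \eqref{eq:couplings} covers correlated Gaussians. It also covers Gaussian or $\pm1$ couplings, each of which is resampled with probability $\delta$. In the latter setting, the crossover takes place when of order $N^{5/3}$ couplings are resampled.
\item Expanding \eqref{eq:limit} in $h$ gives
\[
\varphi(s)=\E\sum_{k,j}m_k\,\Omega_{kj}(s)^2\,\tilde m_j,\qquad m_k=\frac{\int D(z)(z+a_k)^{-1}\,\dd z}{\int D(z)\,\dd z},
\]
with $\tilde m_j$ defined likewise from $\tilde a$.
\end{enumerate}

\subsection{Discussion}
Chatterjee \cite{Ch} proved disorder chaos in the SK model at every temperature, with a bound on $\E\langle R^2\rangle$ of order $1/\log N$ for fixed $\delta$. He also expressed the variance of the free energy as an integral of $\E\langle R^2\rangle$ over $\delta$. At and near the critical point, this identity has been used by Chen and Lam \cite{CL}, Dey and Kang \cite{DK}, Du and Huang \cite{DH1}, and Tierz \cite{Ti}.

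For Gaussian couplings these works give $\E\langle R^2\rangle\le C\min\{N^{-2/3},(N\delta)^{-1}\}$; see \cite{Ti}. The cavity estimates of \cite{DK,DH1} also compare $\E\langle R^2\rangle$ with $(N\delta)^{-1}$ when $\delta\gg N^{-1/3}$. Thus the location of the threshold was already visible in the second moment. To our knowledge, neither the law of $R$ for $\delta>0$ nor the existence of the scaling function was known. At $\delta=0$, formula \eqref{eq:cov} gives the constant term in the expansion $\operatorname{Var}F=\frac16\log N+O(1)$ of \cite{DH1}. The existence of this constant is announced in \cite{Ti}.

The number $N^{5/3}$ is also the threshold found by Bordenave, Lugosi and Zhivotovskiy \cite{BLZ} for the noise sensitivity of the top eigenvector of a Wigner matrix. Formula \eqref{eq:limit} explains the coincidence: at the critical point, the overlap of the Ising model is carried by the edge eigenvectors of the coupling matrix.

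We treat only $\beta=1$, since we use (DH1)--(DH3) at that temperature. It would be interesting to extend the results to the window $\beta=1+O(N^{-1/3})$.

\subsection{Outline of the proof}
We begin with Gaussian couplings and spherical spins. Baik and Lee \cite{BL} analyzed $Z^{\sph}$ through a contour integral, and Nguyen and Sosoe \cite{NS} gave a double contour integral for the Laplace transform of the overlap. Lemma \ref{lem:rep} is the version of the latter formula for two matrices which do not commute. The integrand now depends on the matrix $\Omega^N$ of inner products between the two eigenbases.

The main step is to show that $\Omega^N$ converges (Proposition \ref{prop:flow}). As in the work of Bourgade and Yau \cite{BY}, the squared entries of $\Omega^N$ are governed by a random walk on the eigenvalues. The cost of truncating \eqref{eq:flow} is bounded by the probability that this walk leaves the edge. We estimate that probability with a test function for which the singular drift of the eigenvalues cancels against the jump rates.

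To pass to the cube, we write the moments of $Q$ as inner products of two tensors, each depending on one matrix only. These tensors can be compared one at a time, by the Hilbert space argument of \cite{DH2} (Lemma \ref{lem:transfer}).

Part (b) is proved by Talagrand's cavity method \cite{Ta}. A parity argument shows that every error term contains an additional overlap between the two different systems. This closes the recursion as soon as $\delta\gg N^{-1/3}$ (Proposition \ref{prop:cavity}). General couplings are treated in Section \ref{sec:univ}.

\section{Notation and inputs from random matrix theory}\label{sec:rmt}
Constants $C,c>0$ do not depend on $N$ or $\delta$, and $N$ is always large. Let $W(r)$ be the stationary Ornstein--Uhlenbeck process of GOE matrices with
\[
\E W_{ij}(r)W_{ij}(r')=N^{-1}(1+\mathbf 1_{i=j})\exp\big(-N^{-1/3}|r-r'|\big).
\]
For Gaussian couplings with $\delta<1$, the two coupling matrices can be taken to be $W=W(0)$ and $\tilde W=W(r_N)$, where $r_N=-N^{1/3}\log(1-\delta)$. If $s_N\to s<\infty$, then $r_N\to s$.

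Let $\lambda_1(r)>\dots>\lambda_N(r)$ be the eigenvalues of $W(r)$. Let $u_j(r)$ be unit eigenvectors, chosen continuous in $r$. Set
\[
a^N_j(r)=N^{2/3}(2-\lambda_j(r)),\qquad\Omega^N_{kj}(r)=u_k(0)\cdot u_j(r).
\]
In these variables, Dyson's equations (see \cite[Section 4.3]{AGZ} and \cite{BY}) read
\begin{equation}\label{eq:dbm}
\dd a_j^N=2\,\dd B_j+\Big(\sum_{l\ne j}\frac2{a_j^N-a_l^N}+2N^{1/3}-N^{-1/3}a_j^N\Big)\dd r .
\end{equation}
The matrix $\Omega^N$ solves \eqref{eq:flow} with $a^N$ in place of $a$ and indices at most $N$. The Brownian motions $B_{jl}$ are independent of the eigenvalues.

We use three known results. The first is the convergence of the edge of \eqref{eq:dbm}.

\begin{theorem}[\cite{La,HZ}; see also \cite{So}]\label{thm:edge}
There are continuous random curves $a_1\le a_2\le\cdots$ such that, for each $K$, $(a_1^N,\dots,a_K^N)$ converges in distribution to $(a_1,\dots,a_K)$, for the topology of uniform convergence on compact time intervals.
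\end{theorem}

Up to a reflection and a linear change of time, the limit is the Airy$_1$ line ensemble. At a fixed time it is the reflected Airy$_1$ point process. In particular the points are almost surely distinct, and $a_j\sim(3\pi j/2)^{2/3}$; see \cite[Proposition 1.4]{DH2}.

The second result concerns the function
\[
S_N(z)=\sum_{j=1}^N\frac1{z+a_j^N}-N^{1/3},
\]
evaluated at any fixed time. The optimal local law of Bourgade, Mody and Pain \cite[Theorem 1.1]{BMP}, at the point $2+\ii LN^{-2/3}$, gives
\begin{equation}\label{eq:local}
\limsup_{N\to\infty}\E\big|S_N(\ii L)+\sqrt{\ii L}\big|^2\le CL^{-2}\qquad\text{for every }L\ge1.
\end{equation}

The third is the maximal inequality of Kipnis and Varadhan \cite{KV} for stationary reversible processes. For a Lipschitz function $f$ of the eigenvalues and $r_0>0$, it gives
\begin{equation}\label{eq:KV}
\P\Big(\sup_{r\le r_0}|f(a^N(r))|\ge u\Big)\le\frac Cu\big(\E f^2+r_0\,\E|\nabla f|^2\big)^{1/2}.
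\end{equation}

By Skorokhod's theorem, we realize the processes $a^N$ on one probability space, so that each $a_j^N$ converges to $a_j$ locally uniformly, almost surely. On this space we solve \eqref{eq:flow} with the same independent $B_{jl}$ for all $N$. For each $N$, this preserves the law of $(a^N,\Omega^N)$. Terms with an index larger than $N$ are understood to vanish.

\begin{lemma}\label{lem:S}
The limit in \eqref{eq:S} exists. In probability,
\[
S_N(\ii)\to S(\ii),\qquad\sum_j\Big|\frac1{\ii+a_j^N}-\frac1{\ii+a_j}\Big|^2\to0 .
\]
The same holds for $a^N(r_N)$ and $a(s)$, if $r_N\to s$.
\end{lemma}

\begin{proof}
On the event $\{a_K^N\ge L\}$,
\[
\sum_{j>K}\frac1{1+(a_j^N)^2}\le\sum_j\frac2{L^2+(a_j^N)^2}=\frac2L|\Im S_N(\ii L)|.
\]
By \eqref{eq:local}, the right side has expectation at most $CL^{-1/2}$ for large $N$. Since $a_K\to\infty$, the tails of the series on the left are small in probability, uniformly in large $N$. This gives the second convergence.

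Let $S^{[L]}(z)$ be the expression under the limit in \eqref{eq:S}, and let $S_N^{[L]}(z)$ be its analogue for $a^N$. By what we just proved, $S_N^{[L]}(\ii)\to S^{[L]}(\ii)$ in probability. Also $S_N-S_N^{[L]}=S_N(\ii L)+\sqrt{\ii L}$. By \eqref{eq:local} and Fatou's lemma, the difference $S^{[L]}-S^{[L']}$, which does not depend on $z$, has $L^2$ norm at most $C/L+C/L'$. Hence $S$ exists, and $S_N(\ii)\to S(\ii)$. By stationarity, the argument applies equally at time $r_N$.
\end{proof}

\section{A representation formula for two matrices}
Define $D_N,\tilde D_N$ and $T_N$ as in the introduction, from $a^N=a^N(0)$, $\tilde a^N=a^N(r_N)$, the corresponding functions $S_N$ and $\tilde S_N$, and $\Omega^N=\Omega^N(r_N)$. Up to a constant factor,
\[
D_N(z)=e^{N^{1/3}z/2}\prod_j(z+a_j^N)^{-1/2}.
\]
Consequently
\begin{equation}\label{eq:Dbound}
\frac{|D_N(\gamma+\ii y)|}{D_N(\gamma)}=\prod_j\Big(1+\frac{y^2}{(\gamma+a_j^N)^2}\Big)^{-1/4}\le\Big(1+\frac{y^2}{(\gamma+a_4^N)^2}\Big)^{-1}.
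\end{equation}
The rows and columns of $\Omega^N$ have norm one. The Cauchy--Schwarz inequality therefore gives, for $\Re z=\Re w=\gamma$ and $K\ge0$,
\begin{equation}\label{eq:Tbound}
\sum_{k>K}\sum_j|(T_N)_{kj}|^2\le\Big(\sum_{k>K}(\gamma+a_k^N)^{-2}\Big)^{1/2}\Big(\sum_j(\gamma+\tilde a_j^N)^{-2}\Big)^{1/2}.
\end{equation}
The analogous bound holds for the sum over $j>K$. If $\gamma>2|h|+1-\min(a_1^N,\tilde a_1^N)$, then $\|hT_N\|\le1/2$, so that
\begin{equation}\label{eq:detbound}
\big|\operatorname{tr}\log(I-h^2T_NT_N^\top)\big|\le2h^2\|T_N\|_{\HS}^2 .
\end{equation}

\begin{lemma}\label{lem:rep}
For such $\gamma$, the quantity $\langle e^{hQ}\rangle^{\sph}$ equals the right side of \eqref{eq:limit}, with $D_N,\tilde D_N,T_N$ in place of $D,\tilde D,T$.
\end{lemma}

\begin{proof}
Use the coordinates $\xi_j=N^{-1/3}\sigma\cdot u_j(0)$ and $\tilde\xi_j=N^{-1/3}\tilde\sigma\cdot u_j(r_N)$. Then
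\[
|\xi|^2=N^{1/3},\qquad\tfrac12\sigma\cdot W\sigma=N-\tfrac12\sum_ja_j^N\xi_j^2,\qquad Q=\xi\cdot\Omega^N\tilde\xi,
\]
and similarly for $\tilde\xi$. For $\Re z,\Re w\ge\gamma$, we have
\begin{multline*}
\int_{\mathbb R^{2N}}\exp\Big(-\frac12\sum_j(z+a_j^N)\xi_j^2-\frac12\sum_j(w+\tilde a_j^N)\tilde\xi_j^2+h\,\xi\cdot\Omega^N\tilde\xi\Big)\dd\xi\,\dd\tilde\xi\\
=(2\pi)^N\prod_j(z+a_j^N)^{-1/2}(w+\tilde a_j^N)^{-1/2}\,\det(I-h^2T_NT_N^\top)^{-1/2}.
\end{multline*}
For real $z,w$ this is a Gaussian integral, and the general case follows by analyticity.

In polar coordinates, the left side is a Laplace transform in the two variables $|\xi|^2/2$ and $|\tilde\xi|^2/2$. The function being transformed is continuous. By \eqref{eq:Dbound}--\eqref{eq:detbound}, the transform is integrable on $(\gamma+\ii\mathbb R)^2$. We may therefore invert it at $|\xi|^2=|\tilde\xi|^2=N^{1/3}$. This expresses the integral over the two spheres as the numerator of \eqref{eq:limit}, times a factor independent of $h$. Dividing by the same identity at $h=0$ proves the lemma.
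\end{proof}

\section{Estimates for the eigenvector flow}
Fix $r_0>0$. In this section we use the function
\[
\psi_L(a)=\frac{L^2}{a^2+L^2}=\Re\frac{\ii L}{a+\ii L},\qquad L\ge1.
\]

\subsection{The eigenvalue curves}
\begin{lemma}\label{lem:paths}
For each $L$,
\begin{equation}\label{eq:escape}
\lim_{K\to\infty}\limsup_{N\to\infty}\P\Big(\min_{r\le r_0}a_K^N(r)\le L\Big)=0 .
\end{equation}
Almost surely, $a_j(r)<a_{j+1}(r)$ for all $j$ and all $r\le r_0$.
\end{lemma}

\begin{proof}
Let $f=\sum_j\psi_L(a_j^N)=L|\Im S_N(\ii L)|$. Since $|\psi_L'|\le\psi_L\le1$, we have $|\nabla f|^2\le f$. By \eqref{eq:local} and \eqref{eq:KV}, the variables $\sup_{r\le r_0}f(a^N(r))$ are tight. If $a_1^N(r)\ge-L$ and $a_K^N(r)\le L$, then $f\ge K/2$. The limit in \eqref{eq:escape} is thus at most $\limsup_N\P(\min_{r\le r_0}a_1^N(r)<-L)$. This bound tends to $0$ as $L\to\infty$, by Theorem \ref{thm:edge}. Since the left side of \eqref{eq:escape} is nondecreasing in $L$, it vanishes.

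Fix $j$ and let $g=a_{j+1}^N-a_j^N$ at a fixed time. On the convex set $\{a_1^N<\dots<a_N^N\}$, the GOE eigenvalue density is $g$ times a log-concave function. By Pr\'ekopa's theorem \cite{Pr}, the density of $g$ is $x\,q_N(x)$, with $q_N$ log-concave on $(0,\infty)$. We claim that $q_N$ is bounded near $0$, uniformly in $N$.

Since the limiting gap is positive, there is $m>0$ with $\P(g>2m)\ge1/2$ for large $N$. As $\int_{m/2}^mxq_N(x)\,\dd x\le1$, some $y\in[m/2,m]$ satisfies $q_N(y)\le C_1:=8/(3m^2)$. Suppose that $q_N(x)\ge AC_1$ for some $x<m/2$ and $A>1$. Log-concavity then gives $q_N(u)\le C_1A^{-(u-m)/m}$ for $u\ge m$, so
\[
\frac12\le\P(g>2m)\le\frac83\int_2^\infty vA^{1-v}\,\dd v .
\]
This bounds $A$ by an absolute constant, and proves the claim.

For small $\eps$, apply \eqref{eq:KV} to $f=\min\{1,\,2\log_+(\sqrt\eps/g)/|\log\eps|\}$. This function equals $1$ when $g\le\eps$. By the claim, $\E f^2\le C\eps$ and
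\[
\E|\nabla f|^2\le\frac C{|\log\eps|^2}\int_\eps^{\sqrt\eps}\frac{\dd x}x\le\frac C{|\log\eps|}.
\]
Hence $\P(\min_{r\le r_0}g(r)<\eps)\le C|\log\eps|^{-1/2}$ for large $N$. Let $N\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{The random walk}
Given the process $a^N$, let $I_r$ be the Markov chain on $\{1,\dots,N\}$ which starts at $k$ and jumps from $j$ to $l$ at rate
\[
c_{jl}(r)=\frac2{(a_j^N(r)-a_l^N(r))^2}.
\]
For $K\ge k$, let $p(N,K)$ be the probability that $I_r>K$ for some $r\le r_0$.

\begin{lemma}\label{lem:walk}
For each $k$, $\lim_{K\to\infty}\limsup_{N\to\infty}p(N,K)=0$.
\end{lemma}

\begin{proof}
We drop the superscript $N$. By \eqref{eq:dbm}, the generator of $(a,I)$ maps the function $(a,j)\mapsto\phi(a_j)$ to
\[
2\phi''(a_j)+(2N^{1/3}-N^{-1/3}a_j)\phi'(a_j)+2\sum_{l\ne j}\frac{\phi(a_l)-\phi(a_j)-\phi'(a_j)(a_l-a_j)}{(a_l-a_j)^2}.
\]
For $\phi(a)=(a+z)^{-1}$, the $l$-th summand is $(a_j+z)^{-2}(a_l+z)^{-1}$. The whole expression then equals
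\[
\frac{2S_N(z)+N^{-1/3}a_j}{(a_j+z)^2}+\frac2{(a_j+z)^3}.
\]
Take $z=\ii L$. We find that the drift of the bounded process $\psi_L(a_{I_r}(r))$ is at most $2L^{-1}|S_N(\ii L)|+N^{-1/3}+2L^{-2}$ in absolute value. By \eqref{eq:local} and stationarity, this bound has expectation at most $CL^{-1/2}$ for large $N$.

Let $\tau$ be the minimum of $r_0$ and the first time at which $I_r>K$. Optional stopping gives
\[
\E\psi_L(a_{I_\tau}(\tau))\ge\E\psi_L(a_k(0))-Cr_0L^{-1/2}.
\]
If $I_\tau>K$ and $\min_{r\le r_0}a_K(r)>L$, then $\psi_L(a_{I_\tau}(\tau))\le1/2$. Since $\psi_L\le 1$, it follows that
\[
p(N,K)\le\P\Big(\min_{r\le r_0}a_K(r)\le L\Big)+2\E\big[1-\psi_L(a_k(0))\big]+Cr_0L^{-1/2}.
\]
Let $N\to\infty$, then $K\to\infty$ using \eqref{eq:escape}, and finally $L\to\infty$.
\end{proof}

\subsection{Convergence of the overlap matrix}
Let $\Omega^{N,K}$ and $\Omega^{\infty,K}$ solve \eqref{eq:flow} with indices at most $K$, along the curves $a^N$ and $a$ respectively. The second system is well defined by Lemma \ref{lem:paths}. By It\^o's formula both solutions are orthogonal $K\times K$ matrices. We extend them by zeros.

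\begin{proposition}\label{prop:flow}
For each $s\ge0$, every row of $\Omega^{\infty,K}(s)$ converges in $L^2(\P;\ell^2)$ as $K\to\infty$. The limit $\Omega(s)$ has operator norm at most $1$. If $r_N\to s$, then $\Omega_{kj}^N(r_N)\to\Omega_{kj}(s)$ in probability, for all $k,j$.
\end{proposition}

\begin{proof}
Take $r_0>s$ and $k\le K$. Let $v$ and $\hat v$ be the $k$-th rows of $\Omega^N$ and $\Omega^{N,K}$. For $j\le K$, put $x_j(r)=\E[v_j(r)\hat v_j(r)\mid a^N]$. It\^o's formula gives
\[
\frac{\dd x_j}{\dd r}=\sum_{l\le K,\ l\ne j}c_{jl}(x_l-x_j)-\frac12\sum_{l>K}c_{jl}\,x_j,\qquad x_j(0)=\mathbf 1_{j=k}.
\]
Consider the conditional probability that $I_r=j$ and that the walk has stayed in $\{1,\dots,K\}$ up to time $r$. As a function of $(j,r)$, it solves the same system with $\frac12$ replaced by $1$. By the Feynman--Kac formula, it is at most $x_j(r)$. Since $v$ and $\hat v$ are unit vectors,
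\begin{equation}\label{eq:trunc}
\E|v(r)-\hat v(r)|^2=2-2\,\E\sum_{j\le K}x_j(r)\le2p(N,K),\qquad r\le r_0 .
\end{equation}

Now fix $K$. By Lemma \ref{lem:paths}, the coefficients $(a_l^N-a_j^N)^{-1}$ with $j\ne l\le K$ converge uniformly on $[0,r_0]$, almost surely. Conditionally on the curves, Gronwall's inequality shows that $\Omega^{N,K}(r_N)\to\Omega^{\infty,K}(s)$ in mean square. The entries are bounded, so this also holds unconditionally.

Combining this with \eqref{eq:trunc} for two values of $K$, and using Lemma \ref{lem:walk}, we see that the $k$-th rows of $\Omega^{\infty,K}(s)$ form a Cauchy sequence. The same bounds show that the $k$-th row of $\Omega^N(r_N)$ converges to their limit. The bound on the norm is preserved by entrywise limits.
\end{proof}

\section{The crossover regime}
In this section the couplings are Gaussian.

\subsection{Spherical spins}
\begin{proposition}\label{prop:sph}
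Formula \eqref{eq:limit} defines a random probability measure $\cP_s$, and almost surely
\begin{equation}\label{eq:subgauss}
\log\int e^{hx}\,\cP_s(\dd x)=o(h^2)\qquad(h\to+\infty).
\end{equation}
If $s_N\to s$, the law of $Q$ under $\langle\cdot\rangle^{\sph}$ converges in distribution to $\cP_s$, jointly with its moments.
\end{proposition}

\begin{proof}
Every subsequence has a further subsequence along which the convergence in Lemma \ref{lem:S} and Proposition \ref{prop:flow} holds almost surely. Fix such a subsequence and an outcome in this almost sure event. Fix also $h$, and $\gamma$ as in \eqref{eq:limit}. The identity
\[
S_N(z)=S_N(\ii)+(\ii-z)\sum_j\frac1{(z+a_j^N)(\ii+a_j^N)}
\]
shows that $S_N\to S$ and $D_N\to D$ locally uniformly on $\{\Re z>-a_1\}$. The same holds for $\tilde D_N$. In particular $S$ is real on the real axis.

The entries of $T_N$ converge, and \eqref{eq:Tbound} controls the tails. Thus $T_N\to T$ in Hilbert--Schmidt norm, and the determinants converge. By \eqref{eq:Dbound}--\eqref{eq:detbound} and dominated convergence, the numerator and the denominator in Lemma \ref{lem:rep} converge to those of \eqref{eq:limit}.

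We check that the limiting denominator is not zero; compare \cite[Section 2]{DH2}. Let $v_j=(\gamma+a_j)^{-1}$, so that $\sum v_j^2<\infty=\sum v_j$. Let $g_j$ be independent standard Gaussians. For our fixed outcome, $D(\gamma+\ii y)/D(\gamma)$ is the characteristic function at $-y/2$ of
\[
\zeta=S(\gamma)+\sum_jv_j(g_j^2-1).
\]
So $\int D(z)\,\dd z$ is a nonzero multiple of the continuous density of $\zeta$ at $0$. The variable $\sum_{j\le4}v_jg_j^2$ has a bounded continuous density, positive on $(0,\infty)$. The rest of $\zeta$ is independent of it, and is unbounded below because $\sum v_j=\infty$. Hence the density of $\zeta$ is positive everywhere. The same applies to $\tilde D$.

We have shown that $\langle e^{hQ}\rangle^{\sph}$ converges to a finite limit for every real $h$. Therefore the laws converge, together with their moments, to a probability measure satisfying \eqref{eq:limit}.

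For \eqref{eq:subgauss}, take $\gamma=3h$. The bounds \eqref{eq:Dbound}--\eqref{eq:detbound} hold in the limit. By Cauchy's theorem, the denominator of \eqref{eq:limit} does not depend on $\gamma$. The numerator is at most
\[
\pi^2(\gamma+a_4)(\gamma+\tilde a_4)\,D(\gamma)\tilde D(\gamma)\exp\big(h^2|S'(\gamma)\tilde S'(\gamma)|^{1/2}\big)
\]
in absolute value. As $\gamma\to\infty$, we have $S'(\gamma)=-\sum_j(\gamma+a_j)^{-2}\to0$, and hence $\log D(\gamma)=o(\gamma^2)$. The same is true of $\tilde S$ and $\tilde D$. This bounds the left side of \eqref{eq:subgauss} above by $o(h^2)$. It is nonnegative because $\cP_s$ is symmetric.
\end{proof}

\subsection{Ising spins}
For $p\in\mathbb N$, let $V_p(W)$ be the Gibbs average of the tensor $N^{-p/3}\sigma^{\otimes p}$ in the Ising model with matrix $W$. Let $V_p^{\sph}(W)$ be its spherical analogue. Then
\begin{equation}\label{eq:tensor}
\langle Q^p\rangle=V_p(W)\cdot V_p(\tilde W),\qquad\langle Q^p\rangle^{\sph}=V^{\sph}_p(W)\cdot V^{\sph}_p(\tilde W).
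\end{equation}
By the Cauchy--Schwarz inequality, $\E\langle Q^p\rangle\le\E|V_p|^2$, which is its value at $\delta=0$. Summing over even $p$ and using (DH1), we obtain
\begin{equation}\label{eq:expmom}
\E\langle e^{c|Q|}\rangle\le2\,\E\langle\cosh(cQ)\rangle\le4\qquad\text{for all }\delta\in[0,1].
\end{equation}

\begin{lemma}\label{lem:transfer}
For each $p$, $\E|\langle Q^p\rangle-\langle Q^p\rangle^{\sph}|\to0$ uniformly in $\delta$.
\end{lemma}

\begin{proof}
By (DH1), all moments of $|V_p|$ and $|V_p^{\sph}|$ are bounded in $N$. In view of \eqref{eq:tensor}, it suffices to prove that $\E|V_p-V_p^{\sph}|^2\to0$.

Write $W=U\Lambda U^\top$, with $\Lambda$ diagonal and $U$ Haar distributed and independent of $\Lambda$. For each vertex $\sigma$ of the cube, $U^\top\sigma$ is uniform on the sphere. Hence
\[
\E\big[Z\,(U^\top)^{\otimes p}V_p(W)\mid\Lambda\big]=Z^{\sph}\,V_p^{\sph}(\Lambda).
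\]
Moreover $V_p^{\sph}(W)=U^{\otimes p}V_p^{\sph}(\Lambda)$, and $Z^{\sph}$ depends only on $\Lambda$. It follows that
\[
\E\Big[\frac Z{Z^{\sph}}\,V_p\cdot V_p^{\sph}\Big]=\E|V_p^{\sph}|^2 .
\]
By (DH2) and the Cauchy--Schwarz inequality, removing the factor $Z/Z^{\sph}$ changes the left side by $o(1)$. Thus $\E|V_p-V_p^{\sph}|^2=\E|V_p|^2-\E|V_p^{\sph}|^2+o(1)$. This tends to $0$ by (DH3) and the uniform integrability provided by (DH1).
\end{proof}

\section{The chaotic regime}
The couplings are still Gaussian. Take independent replicas $\sigma^\ell$, sampled from $\mu$ for odd $\ell$ and from $\tilde\mu$ for even $\ell$. Write $R_{\ell\ell'}=N^{-1}\sigma^\ell\cdot\sigma^{\ell'}$ and $\nu(f)=\E\langle f\rangle$. A pair $\{\ell,\ell'\}$ is \emph{mixed} if $\ell$ and $\ell'$ have different parities. In this section $s=N^{1/3}\delta$ and $\kappa=(N\delta)^{-1/2}$. We use the convention $(-1)!!=1$.

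\begin{proposition}\label{prop:cavity}
For even $p,q\ge0$ there are constants $C$ and $s_0$ such that, whenever $s\ge s_0$,
\[
\big|\kappa^{-p-q}\,\nu(R_{12}^pR_{34}^q)-(p-1)!!\,(q-1)!!\big|\le C\,\frac{\log s}s .
\]
\end{proposition}

\begin{proof}
Let $d=p+q$ and $s\ge2$. Constants may depend on $d$.

\emph{Step 1: interpolation.} Multiply all couplings of the last spin, in both systems, by $\sqrt u$. Let $\nu_u$ be the resulting average, so that $\nu_1=\nu$. Put $\eps_\ell=\sigma_N^\ell$ and $R^-_{\ell\ell'}=R_{\ell\ell'}-\eps_\ell\eps_{\ell'}/N$. For a function $f$ of a bounded number of replicas, Gaussian integration by parts gives, as in \cite[Section 1.6]{Ta},
\begin{equation}\label{eq:ibp}
\frac{\dd}{\dd u}\nu_u(f)=\sum_{\ell<\ell'}b_{\ell\ell'}\,\nu_u(f\eps_\ell\eps_{\ell'}R^-_{\ell\ell'}).
\end{equation}
The sum runs over the replicas in $f$ and two new replicas of each parity. The coefficients are bounded. If $\ell,\ell'$ are both replicas of $f$, then $b_{\ell\ell'}$ is the correlation of their couplings, which is $1-\delta$ for a mixed pair. By Gronwall's inequality, $\nu_u(f)\le C\nu(f)$ for $f\ge0$. Under $\nu_0$, the $\eps_\ell$ are independent uniform signs, independent of the other spins.

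We will apply \eqref{eq:ibp} a bounded number of times, so only replicas with indices at most some $n=n(d)$ will occur. With maxima taken over these replicas, set
\[
X=\kappa+\max_{\{\ell,\ell'\}\text{ mixed}}|R_{\ell\ell'}|,\qquad Y=N^{-1/3}+\max_{\ell\ne\ell'}|R_{\ell\ell'}|.
\]
Since $N^{-1/2}\le\kappa\le N^{-1/3}$, we have $N^{-1}\le X^2$ and $X\le Y\le2$. Also $|R^-_{\ell\ell'}|\le Y$ for all pairs, and $|R^-_{\ell\ell'}|\le X$ for mixed pairs. By (DH1) and \eqref{eq:expmom},
\begin{equation}\label{eq:Ytail}
\nu\big(e^{cN^{1/3}Y}\big)\le C .
\end{equation}

\emph{Step 2: expansion.} Let $f$ be a product of $k\le d$ factors, each equal to $R_{12}^-$ or $R_{34}^-$. One application of \eqref{eq:ibp} gives
\begin{equation}\label{eq:first}
\nu(f)=\nu_0(f)+O(\nu(X^kY)),\qquad\nu(\eps_1\eps_2\eps_3\eps_4f)=O(\nu(X^kY)).
\end{equation}
We claim that, for $k<d$,
\begin{equation}\label{eq:key}
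\nu(\eps_1\eps_2f)=(1-\delta)\,\nu(R_{12}^-f)+O(\nu(X^{k+1}Y)).
\end{equation}

To see this, expand $\nu_u(\eps_1\eps_2f)$ at $u=0$ by Taylor's formula, with remainder of order $m=2k+3$. The constant term vanishes. The linear term is $(1-\delta)\nu_0(R_{12}^-f)$, and \eqref{eq:first} lets us replace $\nu_0$ by $\nu$ in it.

The coefficient of order $j\ge2$ is a combination of terms
\[
\nu_0\Big(f\,\eps_1\eps_2\prod_{\{\ell,\ell'\}\in G}\eps_\ell\eps_{\ell'}R^-_{\ell\ell'}\Big),
\]
where $G$ is a multigraph on the replicas with $j$ edges. Such a term vanishes unless the vertices of odd degree in $G$ are exactly $1$ and $2$. In that case $G$ contains a path from $1$ to $2$, and this path contains a mixed edge. The product over $G$ is then bounded by $XY^{j-1}\le CXY$, as required.

Finally, by \eqref{eq:Ytail}, the remainder is at most
\[
C\nu(Y^m)\le CN^{-m/3}\le CN^{-1/3}\kappa^{k+1}\le C\nu(X^{k+1}Y).
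\]
This proves \eqref{eq:key}.

\emph{Step 3: recursion.} Suppose $p\ge2$. By symmetry between sites,
\[
\nu(R_{12}^pR_{34}^q)=\nu(\eps_1\eps_2R_{12}^{p-1}R_{34}^q).
\]
Substitute $R_{\ell\ell'}=R_{\ell\ell'}^-+\eps_\ell\eps_{\ell'}/N$ on the right. Since $N^{-1}\le X^2$, the terms of order $N^{-2}$ and higher are $O(X^{d+1})$. What remains is
\begin{multline*}
\nu\big(\eps_1\eps_2(R_{12}^-)^{p-1}(R_{34}^-)^q\big)+\frac{p-1}N\,\nu\big((R_{12}^-)^{p-2}(R_{34}^-)^q\big)\\
+\frac qN\,\nu\big(\eps_1\eps_2\eps_3\eps_4(R_{12}^-)^{p-1}(R_{34}^-)^{q-1}\big).
\end{multline*}
Apply \eqref{eq:key} to the first term and \eqref{eq:first} to the last. Then replace $R^-$ by $R$, again at a cost $O(X^{d+1})$. The result is
\begin{equation}\label{eq:rec}
\delta\,\nu(R_{12}^pR_{34}^q)=\frac{p-1}N\,\nu(R_{12}^{p-2}R_{34}^q)+O(\nu(X^dY)).
\end{equation}

To bound the error, split according to whether $N^{1/3}Y\le y$, where $y=(d/c)\log s$ and $c$ is the constant in \eqref{eq:Ytail}. Using $N^{-d/3}s^{-d/2}=\kappa^d$ and $N^{-1/3}=\delta/s$, we obtain
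\[
\nu(X^dY)\le yN^{-1/3}\nu(X^d)+CN^{-(d+1)/3}e^{-cy/2}\le C\delta\,\frac{\log s}s\big(\kappa^d+\nu(R_{12}^d)\big).
\]
With $M_{p,q}=\kappa^{-p-q}\nu(R_{12}^pR_{34}^q)$, equation \eqref{eq:rec} becomes
\[
M_{p,q}=(p-1)M_{p-2,q}+O\Big(\frac{\log s}s\,(1+M_{d,0})\Big).
\]
Take $q=0$ first. For large $s$, induction on $d$ shows that $M_{d,0}\le C$. The proposition now follows by induction on $d$, using $M_{0,0}=1$ and $M_{0,q}=M_{q,0}$.
\end{proof}

\section{General couplings}\label{sec:univ}
Let $\pi$ be a law satisfying \eqref{eq:couplings}, and let $\pi^G$ be the centered Gaussian law with the same covariance. Let $\nu$ and $\nu^G$ be the corresponding averages over disorder and replicas. The following comparison is of Lindeberg type. For related arguments see \cite{CH,AC}, and see \cite{Pei} for the critical overlap at $\delta=0$.

\begin{lemma}\label{lem:univ}
For each $n$ there is $C$ such that, for large $N$ and every function $f$ of $n$ replicas,
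\[
\nu(|f|)\le C\nu^G(|f|),\qquad|\nu(f)-\nu^G(f)|\le CN^{-1/6}\,\nu^G(f^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $f\ge0$. Let $\nu^u$ be the average when the pairs of couplings have law $(1-u)\pi^G+u\pi$. For an edge $e=\{i,j\}$, let $\Phi_e(y,\tilde y)$ be the value of $\langle f\rangle$ when $(J_{ij},\tilde J_{ij})/\sqrt N$ is set to $(y,\tilde y)$. Then
\[
\frac{\dd}{\dd u}\nu^u(f)=\sum_e\E\int\Phi_e(x/\sqrt N)\,(\pi-\pi^G)(\dd x).
\]
Write $\langle\cdot\rangle_e$ for the Gibbs average with the edge $e$ removed. Put $\eta_\ell=\sigma_i^\ell\sigma_j^\ell$, and let $y_\ell$ be $y$ or $\tilde y$ according to whether $\ell$ is odd or even. We have
\begin{equation}\label{eq:Phi}
\Phi_e(y,\tilde y)=\frac{\big\langle f\prod_{\ell\le n}(1+\eta_\ell\tanh y_\ell)\big\rangle_e}{\prod_{\ell\le n}(1+\langle\eta_\ell\rangle_e\tanh y_\ell)} .
\end{equation}
The ratio $\Phi_e/\langle f\rangle_e$ lies between $e^{-C(|y|+|\tilde y|)}$ and $e^{C(|y|+|\tilde y|)}$. In particular $\E\langle f\rangle_e\le C\nu^u(f)$. Each derivative of $\Phi_e$ of order at most five is a bounded combination of Gibbs averages of $f$ times signs, so it is bounded by $C\Phi_e$.

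Expand $\Phi_e$ to fourth order at the origin. The terms of order at most three integrate to zero against $\pi-\pi^G$. The remainder contributes $O(N^{-5/2}\nu^u(f))$. By \eqref{eq:Phi}, each fourth order coefficient is a linear combination of averages $\langle f\prod_{\ell\in A}\eta_\ell\rangle_e$. Here $A$ ranges over a bounded family of \emph{nonempty} sets of distinct replicas, possibly including new ones. Restoring the edge $e$ changes the expectation of such an average by $O(N^{-1/2}\nu^u(f))$.

Let $R_A=N^{-1}\sum_i\prod_{\ell\in A}\sigma_i^\ell$. The sum of $\prod_{\ell\in A}\eta_\ell$ over all edges is $(N^2R_A^2-N)/2$. We conclude that
\begin{equation}\label{eq:lind}
\Big|\frac{\dd}{\dd u}\nu^u(f)\Big|\le C\sum_A\nu^u(fR_A^2)+CN^{-1/2}\nu^u(f).
\end{equation}
Since $|R_A|\le1$, Gronwall's inequality gives $\nu^u(f)\le C\nu^G(f)$. This is the first assertion.

Apply it to $fR_A^2$, and use $R_A^4\le R_A^2$, to get
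\[
\nu^u(fR_A^2)\le C\,\nu^G(f^2)^{1/2}\,\nu^G(R_A^2)^{1/2}.
\]
As $A$ is nonempty, for Gaussian couplings we have
\[
\nu^G(R_A^2)\le N^{-2}\sum_{i,j}\E|\mu(\sigma_i\sigma_j)|\le\nu^G(R_{13}^2)^{1/2}\le CN^{-1/3},
\]
by (DH1). Integrating \eqref{eq:lind} over $u\in[0,1]$ proves the second assertion.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:scaling}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Suppose first that the couplings are Gaussian. By Proposition \ref{prop:sph} and Lemma \ref{lem:transfer}, the sequence $(\langle Q^p\rangle)_{p\ge1}$ converges in distribution to the moment sequence of $\cP_s$. This measure has a finite Laplace transform, so its moments determine it. The method of moments now gives the convergence of the laws.

For general couplings, apply Lemma \ref{lem:univ} to $f=\prod_{k=1}^m\chi_k(N^{1/3}R_{2k-1,2k})$, with $\chi_k$ bounded and continuous. It shows that $\E\prod_k\langle\chi_k(Q)\rangle$ has the same limit as in the Gaussian case. Hence the law of $Q$ again converges in distribution to $\cP_s$. By \eqref{eq:expmom} and the first part of Lemma \ref{lem:univ}, $\E\langle e^{c|Q|}\rangle\le C$. A truncation then gives the joint convergence of the moments, and the convergence of their expectations. Finally, \eqref{eq:subgauss} fails for every nondegenerate Gaussian law.

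(b) The odd moments vanish, by the symmetry $\sigma\mapsto-\sigma$. For even $p$ we have $\langle R^p\rangle^2=\langle R_{12}^pR_{34}^p\rangle$. For Gaussian couplings, Proposition \ref{prop:cavity} shows that the mean and the second moment of $\kappa^{-p}\langle R^p\rangle$ tend to $(p-1)!!$ and to its square. It also shows that $f=\kappa^{-p-q}R_{12}^pR_{34}^q$ satisfies $\nu^G(f^2)\le C$. By Lemma \ref{lem:univ}, the same limits hold for general couplings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
For $0\le s\le N^{1/3}$, let $\varphi_N(s)$ be the value of $\E\langle Q^2\rangle$ for Gaussian couplings with $\delta=sN^{-1/3}$. By Theorem \ref{thm:main}(a), $\varphi_N(s_N)\to\varphi(s)$ whenever $s_N\to s$. Hence $\varphi$ is continuous, and $\varphi_N\to\varphi$ locally uniformly. By Proposition \ref{prop:cavity},
\begin{equation}\label{eq:tail}
|s\varphi_N(s)-1|\le C\,\frac{\log s}s,\qquad s_0\le s\le N^{1/3}.
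\end{equation}
Letting $N\to\infty$ gives the same bound for $\varphi$.

Expand $V_2$ in Hermite polynomials of the couplings. By \eqref{eq:tensor} and Mehler's formula,
\[
\varphi_N(s)=\sum_{k\ge0}w_{N,k}\,(1-sN^{-1/3})^k,\qquad w_{N,k}\ge0 .
\]
So $\varphi$ is completely monotone, and by Bernstein's theorem it is the Laplace transform of a finite measure. By \eqref{eq:tail} it is not constant. It is therefore positive and strictly decreasing.

To prove \eqref{eq:scaling}, it suffices to consider sequences along which $s_N$ converges in $[0,\infty]$. For a finite limit, use Theorem \ref{thm:main}(a) and the positivity of $\varphi$. For an infinite limit, both sides of \eqref{eq:scaling} are asymptotic to $1/(N\delta)$, by Theorem \ref{thm:main}(b) and \eqref{eq:tail}.

For Gaussian couplings, integration by parts gives Chatterjee's identity \cite{Ch},
\[
-\frac{\dd}{\dd\delta}\E[F\tilde F]=\frac1N\sum_{i<j}\E\big[\mu(\sigma_i\sigma_j)\tilde\mu(\sigma_i\sigma_j)\big]=\frac12\big(N\E\langle R^2\rangle-1\big).
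\]
The two systems are independent at $\delta=1$. Integrating from $\delta$ to $1$, we obtain \eqref{eq:cov} with $\varphi_N$ in place of $\varphi$ and with no error term. For $s\ge s_0$, \eqref{eq:tail} bounds $|\varphi_N-\varphi|$ by the integrable function $Cs^{-2}\log s$. By dominated convergence, $\int_0^{N^{1/3}}|\varphi_N-\varphi|\,\dd s\to0$, and \eqref{eq:cov} follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AGZ} G.~W. Anderson, A.~Guionnet and O.~Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.
\bibitem{As1} T.~Aspelmeier, Bond chaos in the Sherrington--Kirkpatrick model, J. Phys. A 41 (2008); arXiv:0802.3204.
\bibitem{As2} T.~Aspelmeier, Free-energy fluctuations and chaos in the Sherrington--Kirkpatrick model, Phys. Rev. Lett. 100 (2008); arXiv:0712.3586.
\bibitem{AC} A.~Auffinger and W.-K. Chen, Universality of chaos and ultrametricity in mixed $p$-spin models, Comm. Pure Appl. Math. 69 (2016).
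\bibitem{BL} J.~Baik and J.~O. Lee, Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model, J. Stat. Phys. 165 (2016).
\bibitem{BLZ} C.~Bordenave, G.~Lugosi and N.~Zhivotovskiy, Noise sensitivity of the top eigenvector of a Wigner matrix, Probab. Theory Related Fields 177 (2020).
\bibitem{BMP} P.~Bourgade, K.~Mody and M.~Pain, Optimal local law and central limit theorem for $\beta$-ensembles, Comm. Math. Phys. 390 (2022).
\bibitem{BY} P.~Bourgade and H.-T. Yau, The eigenvector moment flow and local quantum unique ergodicity, Comm. Math. Phys. 350 (2017).
\bibitem{BM} A.~J. Bray and M.~A. Moore, Chaotic nature of the spin-glass phase, Phys. Rev. Lett. 58 (1987).
\bibitem{CH} P.~Carmona and Y.~Hu, Universality in Sherrington--Kirkpatrick's spin glass model, Ann. Inst. H. Poincar\'e Probab. Statist. 42 (2006).
\bibitem{Ch} S.~Chatterjee, Disorder chaos and multiple valleys in spin glasses, arXiv:0907.3381.
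\bibitem{CL} W.-K. Chen and W.-K. Lam, Order of fluctuations of the free energy in the SK model at critical temperature, ALEA 16 (2019).
\bibitem{DK} P.~S. Dey and T.~Kang, Fluctuations for the Sherrington--Kirkpatrick spin glass model near the critical temperature, arXiv:2603.05636.
\bibitem{DH1} H.~Du and B.~Huang, Fluctuations of the Sherrington--Kirkpatrick free energy at critical temperature, arXiv:2607.02172.
\bibitem{DH2} H.~Du and B.~Huang, Overlap distribution of the critical Sherrington--Kirkpatrick model, arXiv:2608.08752.
\bibitem{HZ} J.~Huang and L.~Zhang, A convergence framework for Airy$_\beta$ line ensemble via pole evolution, arXiv:2411.10586.
\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).
\bibitem{La} B.~Landon, Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$, arXiv:2009.11176.
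\bibitem{NS} V.~L. Nguyen and P.~Sosoe, Central limit theorem near the critical temperature for the overlap in the 2-spin spherical SK model, J. Math. Phys. 60 (2019).
\bibitem{Pei} Y.~R. Pei, Disorder transfer for the critical SK overlap law, arXiv:2609.14273.
\bibitem{Pr} A.~Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973).
\bibitem{So} S.~Sodin, A limit theorem at the spectral edge for corners of time-dependent Wigner matrices, Int. Math. Res. Not. (2015).
\bibitem{Ta} M.~Talagrand, \emph{Mean Field Models for Spin Glasses, Volume I}, Springer, 2011.
\bibitem{Ti} M.~Tierz, Critical free-energy variance in the Sherrington--Kirkpatrick model, arXiv:2610.00011.
\end{thebibliography}

\end{document}
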